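\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\pw}{pw}

\title{Interval completions of small width:\\ approximating pathwidth as well as treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The pathwidth of a graph is the smallest clique number of an interval supergraph, minus one. The best known approximation ratios are $\log^{1+o(1)}n$, due to Bansal, Katzelnick and Schwartz, and $\Oh(t\sqrt{\log t})$ for graphs of treewidth $t$, due to Groenland, Joret, Nadara and Walczak. We give a randomized polynomial-time algorithm with ratio $\Oh(\sqrt{\log t})$, which matches the best ratio known for treewidth. We also obtain a constant ratio on planar graphs and on every proper minor-closed class, and a constant ratio on all graphs in time $2^{\Oh(t)}n^{\Oh(1)}$. Analogous results hold for cutwidth, minimum linear arrangement, and the minimum size of an interval supergraph. All of them follow from one reduction to sparsest cut that loses only a constant factor.
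\end{abstract}

\section{Introduction}\label{sec:intro}

In a \emph{completion problem} we add edges to a graph so that it enters a prescribed class, such as chordal, interval or proper interval graphs. There are two classical ways to measure a completion. The first counts edges. The second takes the size of the largest clique, and for the three classes above it gives, up to an additive one, \emph{treewidth}, \emph{pathwidth} and \emph{bandwidth}. Guided by this correspondence, Bliznets, Fomin, Pilipczuk and Pilipczuk~\cite{pic,ic} showed that the minimum number of added edges can be found in subexponential parameterized time for (proper) interval graphs, as was known for chordal graphs.

For the second measure, interval graphs have lagged behind chordal graphs. Treewidth can be approximated as well as sparse vertex cuts, up to a constant factor. In this way Feige, Hajiaghayi and Lee~\cite{fhl} obtained the ratio $\Oh(\sqrt{\log t})$ for graphs of treewidth $t$, and a constant ratio for graphs excluding a fixed minor. The standard method for pathwidth, and for its edge analogue \emph{cutwidth}, is recursive bisection~\cite{bghk,lr}. Cuts from different levels of the recursion pile up, and this costs an additional factor of $\log n$. Bansal, Katzelnick and Schwartz~\cite{bks} improved the resulting ratio from $\Oh(\log^{3/2}n)$ to $\log^{1+o(1)}n$ for both parameters. Groenland, Joret, Nadara and Walczak~\cite{gjnw} obtained the ratio $\Oh(t\sqrt{\log t})$ for pathwidth. To our knowledge, no ratio $o(\log n)$ was known even for planar graphs.

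More is known when the objective is a sum. \emph{Minimum linear arrangement} asks for an ordering of the vertices with the least total edge length. It has ratio $\Oh(\sqrt{\log n}\log\log n)$ in general~\cite{chkr,fl} and $\Oh(\log\log n)$ on planar graphs~\cite{rr}. The former ratio also holds for the total number of edges of an interval supergraph~\cite{chkr}. For that problem the factor $\log\log n$ can be removed by combining a recent reduction of Sheng, Bai and Xiao~\cite{sbx} with the algorithm of~\cite{acmm}. See Bonnet~\cite{bonnet} for recent hardness results on these problems.

\vskip 0.3cm
\noindent{\bf Our Results.} We show that arranging a graph along a path, instead of a tree, costs only a constant factor in the approximation ratio.

\begin{theorem}\label{thm:main}
Let $G$ be an $n$-vertex graph of treewidth at most $t$, where $t\ge2$. A path decomposition of $G$ of width at most $\rho\cdot\pw(G)$ can be computed
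\begin{enumerate}[(a)]
\item with $\rho=\Oh(\sqrt{\log t})$, in randomized polynomial time;
\item with $\rho=\Oh_r(1)$, in randomized polynomial time, if $G$ has no $K_r$ minor;
\item with $\rho=\Oh(1)$, in deterministic time $2^{\Oh(t)}n^{\Oh(1)}$.
\end{enumerate}
\end{theorem}

In particular, the ratio in (a) is $\Oh(\sqrt{\log n})$ on every graph.

\begin{theorem}\label{thm:others}
The guarantees (a)--(c) also hold for minimizing the total number of edges of an interval supergraph of $G$. If $t$ is an upper bound on the cutwidth of $G$, then they hold for cutwidth and for minimum linear arrangement.
\end{theorem}

Behind both theorems is a combinatorial fact. Let the \emph{load} of an element in an ordering of a hypergraph be the number of edges that contain it or pass over it.

\begin{theorem}\label{thm:median}
There is an absolute constant $C$ with the following property. For every hypergraph and every probability distribution on its orderings, there is a single ordering in which every element has load at most $C$ times its expected load.
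\end{theorem}

Let us outline the proof. Each element $v$ holds a budget $x_{v,e}$ for each edge $e$, which one may read as the probability that $e$ contributes to the load of $v$. When the recursion descends into a set $B\ni v$, the budget for edges not contained in $B$ is no longer needed, and $v$ may spend it. We look for an ordered partition in which \emph{every} element can pay, from the budget released in this way, for the two cuts around its part. The costs then telescope, whatever the depth of the recursion.

We build the partition using cuts of size $\Oh(\sigma)$, for $\sigma=\frac12,1,2,4,\ldots$. At a given scale the obstacles are \emph{cores}: well-connected sets whose elements cannot pay yet. Among any three disjoint cores, one almost separates the other two. Indeed, in every ordering some core lies in the middle, and connections that bypass it would provide its elements with budget. So the cores lie along a line. We recover this line by a local search over integer potentials, whose level sets give the required cuts.

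Several ingredients have earlier sources. Paying for cuts with the part of a fractional solution that the recursion discards is an idea of Rao and Richa~\cite{rr}, who apply it to the total cost. The variables $x_{v,e}$ are betweenness variables, as in~\cite{corst}. The argument with three cores is a quantitative form of the asteroidal triple obstruction~\cite{lb}, which also underlies~\cite{gjnw}. Well-linked sets and the orientation of small cuts are standard tools from the theory of treewidth and tangles~\cite{rs}. We find the budgets by the round-or-cut use of the ellipsoid method~\cite{cflp}.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Hypergraphs and orderings.}
A hypergraph $\HH=(V,E)$ has \emph{elements} $V$ and $m=|E|$ \emph{edges}. Parallel edges are allowed. We assume that every edge has at least two elements and every element lies in an edge. This is harmless: one-element edges contribute the same load to all orderings, and isolated elements can be placed last.

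In an ordering $\pi$ of $V$, an edge $e$ \emph{spans} $v$ if $\min\pi(e)\le\pi(v)\le\max\pi(e)$. The number of edges spanning $v$ is $\load_\pi(v)$. The \emph{branchwidth} of $\HH$ is the least $b$ for which $V$ can be mapped injectively to the leaves of a subcubic tree so that, for each tree edge, at most $b$ edges of $\HH$ have elements on both of its sides.

\paragraph{Cuts.}
The following notation is relative to a set $U\subseteq V$, and refers only to edges contained in $U$. For $A\subseteq U$, let $\delta(A)$ be the set of edges meeting both $A$ and $U\setminus A$, and let $f(A)=|\delta(A)|$. The function $f$ is symmetric and submodular. Each of $f(A\cap B)$, $f(A\cup B)$ and $f(A\setminus B)$ is at most $f(A)+f(B)$.

For disjoint $A,B$, let $i(A,B)$ be the number of edges meeting both. An edge of $\delta(A)$ that misses $B$ lies in $\delta(A\cup B)\setminus\delta(B)$, and symmetrically. Hence
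\begin{equation}\label{eq:split}
f(A)+f(B)\le f(A\cup B)+2i(A,B).
\end{equation}

\begin{lemma}\label{lem:menger}
Given $T\subseteq B\subseteq U$, one can find in polynomial time a set $Y$ minimizing $f(Y)$ subject to $T\subseteq Y\subseteq B$, together with nonnegative integer weights $\lambda$ supported on $T$, such that $\lambda(T)=f(Y)$ and $\lambda(Z)\le f(Z)$ for all $Z\subseteq B$.
\end{lemma}
\begin{proof}
Compute a maximum flow from $T$ to $U\setminus B$ in the incidence graph, giving capacity one to edges of $\HH$ and infinite capacity to elements. This yields $Y$, and $f(Y)$ paths no two of which share an edge of $\HH$. Let $\lambda(v)$ count the paths starting at $v$. Every path starting in $Z$ uses an edge of $\delta(Z)$.
\end{proof}

Given nonzero weights $\lambda$ and an ordering, call $v$ \emph{central} if the elements up to $v$ carry at least a third of the weight, and so do the elements from $v$ on (both including $v$). The elements failing either condition carry less than a third each. So the central elements carry at least a third of the weight.

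\paragraph{Linked sets.}
Fix $L\ge1$. A set $B\subseteq U$ is \emph{linked} if every partition $(B_1,B_2)$ of $B$ satisfies
\[
\min(f(B_1),f(B_2))\le L\cdot i(B_1,B_2).
\]
A partition into two nonempty sets is \emph{sparse} if $6i(B_1,B_2)\le\min(f(B_1),f(B_2))$. An \emph{$L$-oracle} receives $B\subseteq U\subseteq V$, and either returns a sparse partition of $B$ or correctly reports that $B$ is linked. We obtain oracles from the following result.

\begin{theorem}[\cite{fhl}]\label{thm:fhl}
Consider a graph with nonnegative vertex costs $c$ and vertex weights $\mu$, of which $k\ge2$ are nonzero. Among partitions $(A,S,B)$ of the vertices with no edge between $A$ and $B$, one can find in randomized polynomial time a partition minimizing $c(S)/(\mu(A\cup S)\mu(B\cup S))$ within a factor $\Oh(\sqrt{\log k})$. For $K_r$-minor-free graphs the factor is $\Oh_r(1)$.
\end{theorem}

Repetition makes the error probability exponentially small, so we assume that all calls succeed.

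\begin{lemma}\label{lem:oracle}
Let $\HH$ have branchwidth at most $b$, where $b\ge2$. There is an $L$-oracle
\begin{enumerate}[(a)]
\item with $L=\Oh(\sqrt{\log b})$, running in randomized polynomial time;
\item with $L=\Oh_r(1)$, running in randomized polynomial time, if the incidence graph of $\HH$ has no $K_r$ minor;
\item with $L=7$, running in deterministic time $2^{\Oh(b)}$ times a polynomial.
\end{enumerate}
\end{lemma}
\begin{proof}
Assign each edge of $\delta(B)$ to one of its elements in $B$. Let $\mu(v)$ count the edges assigned to $v$, and let $M=\mu(B)$. For $Y\subseteq B$ we have
\[
\mu(Y)\le f(Y)\le\mu(Y)+i(Y,B\setminus Y).
\]
Let the \emph{ratio} of a partition be $i(B_1,B_2)/\min(\mu(B_1),\mu(B_2))$, or $\infty$ if the denominator is zero. A partition of ratio at most $1/6$ is sparse. If all ratios exceed $1/(6\alpha)$, then $B$ is linked with $L=6\alpha+1$. Thus an $\alpha$-approximation of the least ratio gives a $(6\alpha+1)$-oracle.

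Apply Theorem~\ref{thm:fhl} to the incidence graph between $B$ and the edges, with unit costs on edges and prohibitive costs on elements. Since $\mu(B_1)\mu(B_2)$ is within a factor two of $M\min(\mu(B_1),\mu(B_2))$, this proves (b). In general it gives $\alpha=\Oh(\sqrt{\log(M+2)})$.

Every element lies in at most $b$ edges, so it has weight at most $b$. If $M\ge3b$, some edge of the tree defining branchwidth has weight at least $M/3$ on each side. This gives a partition of ratio at most $3b/M$. So if no sparse partition is found, then $M\le18\alpha b$, whence $\log(M+2)=\Oh(\log b)$. This proves (a).

For (c), take $j=1,2,\ldots,M$ in turn, and choose integer weights $\mu_j\le\mu$ of total $j$. Compute the least ratio for $\mu_j$ exactly, using one minimum cut for each bipartition of its support. Stop if the ratio is at most $1/6$, as the partition is then sparse. By the previous paragraph $j$ never exceeds $18b$. If we finish $j=M$ without stopping, then $B$ is linked with $L=7$.
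\end{proof}

\paragraph{A common formulation.}
All our algorithms are instances of the next theorem.

\begin{theorem}\label{thm:general}
Given $\HH$, nonnegative integer vectors $a_1,\ldots,a_q$ indexed by $V$, and an $L$-oracle, one can find in polynomial time an ordering $\pi$ minimizing $\max_j\sum_v a_j(v)\load_\pi(v)$ within a factor $\Oh(L)$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:others} from Theorem~\ref{thm:general}]
Remove the isolated vertices of $G$. For each problem we give a hypergraph of branchwidth $\Oh(t)$. Its incidence graph is a subdivision of $G$, possibly with pendant vertices, so it is $K_r$-minor-free when $G$ is (for $r\ge3$). Lemma~\ref{lem:oracle} then applies. If the value of $L$ is not known, we try all powers of two up to $2m$, with a polynomial time limit, and keep the best ordering.

\emph{Cutwidth and linear arrangement.} Take $\HH=G$. The load of $v$ lies between the maximum and the sum of the two cuts next to $v$. So the maximum load is within a factor two of the width of the ordering, and a caterpillar shows that the branchwidth is at most $2t$. The total load is the total edge length plus $|E(G)|$, which is within a factor two of the total edge length.

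\emph{Pathwidth.} The elements are the vertices and the edges of $G$. For each vertex $v$ there is an edge $e_v$ of $\HH$, consisting of $v$ and the edges of $G$ at $v$. Attaching the elements as leaves to a subcubic tree decomposition shows that the branchwidth is at most $t+1$. In any ordering, the positions spanned by $e_v$ form an interval $I_v=[l_v,r_v]$. These intervals represent a supergraph of $G$ whose clique number is the maximum load. Conversely, given a path decomposition, assign each element to a bag containing it and sort the elements by bags. Every load is then at most the size of a bag. So the optimum maximum load is $\pw(G)+1$.

\emph{Size of an interval supergraph.} Use the same hypergraph, with objective $\Lambda=\sum_{v\in V(G)}\load(v)$. Suppose $G$ has an interval supergraph with $s$ edges, and take a model with distinct endpoints. Place each vertex at its left endpoint, and each edge of $G$ in the interior of the intersection of its two intervals. This gives $\Lambda\le|V(G)|+s\le3s$.

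Conversely, in any ordering $\pi$ at most $3\Lambda$ pairs of the intervals $I_v$ intersect. At most $\Lambda$ pairs have $\pi(v)\in I_u$ or $\pi(u)\in I_v$. The others form the set $R$ of pairs $(u,v)$ with $\pi(u)<l_v\le r_u<\pi(v)$. Let $d^+(u)$ and $d^-(v)$ be out- and indegrees in $R$. Let $n^+(u)$ count the intervals $[\pi(w),r_w]$ meeting $[\pi(u),r_u]$, and let $n^-(v)$ count the intervals $[l_w,\pi(w)]$ meeting $[l_v,\pi(v)]$. Each of $n^+$ and $n^-$ sums to at most $2\Lambda$. For $(u,v)\in R$, the points $r_u$ and $l_v$ witness that $n^-(v)\ge d^+(u)$ and $n^+(u)\ge d^-(v)$. Hence
\[
2|R|\le\sum_{(u,v)\in R}\left(\frac{d^+(u)}{d^-(v)}+\frac{d^-(v)}{d^+(u)}\right)\le\sum_v n^-(v)+\sum_u n^+(u)\le4\Lambda.\qedhere
\]
\end{proof}

\section{Budgets}\label{sec:budgets}

In this section we reduce Theorems~\ref{thm:median} and~\ref{thm:general} to a statement about a single scale.

\begin{definition}
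A \emph{budget vector} is a vector $x\in[0,1]^{V\times E}$ with $x_{v,e}=1$ whenever $v\in e$. For an ordering $\pi$, let $x^\pi_{v,e}=1$ if $e$ spans $v$, and $x^\pi_{v,e}=0$ otherwise. A \emph{refutation} of $x$ is a nonnegative vector $c$ such that $\langle c,x^\pi\rangle>2\langle c,x\rangle$ for every ordering $\pi$.
\end{definition}

\begin{theorem}\label{thm:round}
Given a budget vector $x$ and an $L$-oracle, one can find in polynomial time either a refutation of $x$, or an ordering in which every $v$ has load at most $\Oh(L)\cdot\sum_e x_{v,e}$.
\end{theorem}

A convex combination of the vectors $x^\pi$ has no refutation. So Theorem~\ref{thm:round} with $L=7$ implies Theorem~\ref{thm:median}.

\begin{proof}[Proof of Theorem~\ref{thm:general} from Theorem~\ref{thm:round}]
For $T=1,2,4,\ldots$, run the central-cut ellipsoid method~\cite{gls} on the coordinates $x_{v,e}$ with $v\notin e$. If the center $x$ violates $0\le x\le1$ or one of the constraints $\sum_{v,e}a_j(v)x_{v,e}\le2T$, cut with that constraint. Otherwise apply Theorem~\ref{thm:round}. If it returns an ordering, the cost is $\Oh(LT)$ and we stop. If it returns a refutation $c$, keep the halfspace $\{y:\langle c,y\rangle\ge\langle c,x\rangle\}$. Note that $c$ is nonzero on the free coordinates, because $\langle c,x^\pi\rangle\neq\langle c,x\rangle$.

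Suppose that some ordering $\pi$ has cost at most $T$. Consider the box of budget vectors $y$ with $y_{v,e}\ge1/2$ where $x^\pi_{v,e}=1$, and $y_{v,e}\le1/m$ elsewhere. Its points satisfy $y\ge x^\pi/2$ and $\sum_e y_{v,e}\le\load_\pi(v)+1\le2\load_\pi(v)$. So no cut removes any of them. All sides of the box have length at least $1/(2m)$. Therefore an ordering is returned within a fixed polynomial number of steps. If this number is exceeded, we double $T$.
\end{proof}

Fix $x$ and the oracle for the rest of the paper. Whenever a subroutine finds a refutation, the whole algorithm stops and returns it. We use the constants
\[
K=1000,\qquad N=40K+3,\qquad \eps=N^{-4},\qquad\text{and set}\qquad\theta=\frac{\eps}{54L}.
\]
Constants hidden in $\Oh(\cdot)$ are from now on absolute; in particular they do not depend on $L$.

Fix $U\subseteq V$. For $v\in B\subseteq U$, the budget that $v$ releases when we pass from $U$ to $B$ is
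\[
\out(v,B)=\sum_{e\subseteq U,\ e\not\subseteq B}x_{v,e}.
\]
We write $\out^\pi$ for the same expression with $x^\pi$ in place of $x$.

\begin{definition}
Let $W\subseteq U$ and $\sigma>0$. An element $v\in W\cap B$ is \emph{poor in $B$} if $\out(v,B)<\theta\sigma$. The set $B$ is \emph{paid} if no element is poor in it. The set $W$ is \emph{$\sigma$-coherent} if, for every $A\subseteq U$ with $f(A)\le\sigma$, at least one of $A$ and $U\setminus A$ is paid.
\end{definition}

The words poor and paid always refer to the current $W$ and $\sigma$. Subsets of paid sets are paid. Hence, if $W$ is $\sigma$-coherent, then
\begin{equation}\label{eq:coherent}
f(A)>\sigma\quad\text{whenever $A$ contains one unpaid set and is disjoint from another.}
\end{equation}
Sections~\ref{sec:cores} and~\ref{sec:sweep} prove the following.

\begin{theorem}\label{thm:sweep}
Let $\sigma\ge1/2$ be a power of two and let $W\subseteq U$ be $\sigma$-coherent. In polynomial time one can find a refutation, or an ordered partition $(S_1,\ldots,S_q)$ of $U$ such that for every $p$,
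\begin{enumerate}
\item $f(S_1\cup\cdots\cup S_p)=\Oh(\sigma)$, and
\item $S_p$ is paid or $W\cap S_p$ is $2\sigma$-coherent.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:round} from Theorem~\ref{thm:sweep}]
We order a given set $U$ recursively, counting only the edges contained in $U$, and start with $U=V$. There is nothing to do if $|U|=1$. If $U$ is disconnected, we concatenate orderings of its components. Otherwise only $\emptyset$ and $U$ satisfy $f\le1/2$, so $U$ is $\frac12$-coherent.

Consider a $\sigma$-coherent set $W$ with $|W|\ge2$. We claim that $\{v\}$ is paid for every $v\in W$. Suppose not. Then $f(\{v\})\le\out(v,\{v\})<\theta\sigma\le\sigma$. Any other $u\in W$ has $\out(u,U\setminus\{v\})\le f(\{v\})<\theta\sigma$. So both sides of this cut are unpaid, contradicting coherence. The claim also shows that $\theta\sigma\le m$.

Starting with $(W,\sigma)=(U,1/2)$, apply Theorem~\ref{thm:sweep} and replace $W$ by the sequence of nonempty sets $W\cap S_p$. Declare the paid ones \emph{final}. Each of the others is $2\sigma$-coherent and, by the claim, has at least two elements. Refine it in the same way at scale $2\sigma$, keeping $U$ fixed. Since $\theta\sigma\le m$ throughout, we reach an ordered partition of $U$ into final sets in polynomial time. They are proper subsets of $U$, because $\out(v,U)=0$. We order each of them recursively and concatenate the results.

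Let $v$ lie in a final set $F$ created at scale $\sigma$. Let $U=W_0\supseteq W_1\supseteq\cdots\supseteq W_k=F$ be the sets that led to it. Thus $W_j$ was refined at scale $2^{j-1}$, and $\sigma=2^{k-2}$. Take an edge $e\subseteq U$ that spans $v$ and is not contained in $F$. For some $j$ it is contained in $W_j$ but not in $W_{j+1}=W_j\cap S_p$. As it spans $v$, it lies in $\delta(S_1\cup\cdots\cup S_{p-1})$ or in $\delta(S_1\cup\cdots\cup S_p)$. So the number of such edges is
\[
\sum_{j<k}\Oh(2^{j-1})=\Oh(\sigma)=\Oh(1/\theta)\cdot\out(v,F).
\]
By induction, at most $\Oh(1/\theta)\sum_{e\subseteq F}x_{v,e}$ edges contained in $F$ span $v$, with the same hidden constant. The two bounds add up to $\Oh(1/\theta)\sum_{e\subseteq U}x_{v,e}$, and $1/\theta=\Oh(L)$. The recursion visits fewer than $2|V|$ sets $U$.
\end{proof}

\section{Cores}\label{sec:cores}

From now on $U$, $\sigma$ and a $\sigma$-coherent set $W$ are fixed. We first give a condition that implies $2\sigma$-coherence and can be tested efficiently.

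\begin{definition}
Distinct elements $u,v\in W$ form a \emph{conflict} if some set $A\subseteq U$ with $u\in A$ and $v\notin A$, called a \emph{witness}, satisfies
\[
f(A)+\frac{\out(u,A)+\out(v,U\setminus A)}{\theta}\le6\sigma.
\]
A set is \emph{finished} if it is paid or contains no conflict.
\end{definition}

The left-hand side is submodular in $A$: it is the sum of $f$, a weighted coverage function of $U\setminus A$, and a weighted coverage function of $A$. So all conflicts, with witnesses, can be found in polynomial time~\cite{gls}. If $S$ contains no conflict, then $W\cap S$ is $2\sigma$-coherent, since a violating cut would be a witness. Hence finished sets satisfy the second condition of Theorem~\ref{thm:sweep}.

\begin{definition}
A \emph{core} is an unpaid set $B$ with $f(B)\le300\sigma$ for which one of the following holds:
\begin{enumerate}
\item $f(B)\le\sigma$; or
\item $B$ is linked, and some set $Y$ minimizing $f$ among the subsets of $B$ that contain all elements poor in $B$ is unpaid.
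\end{enumerate}
\end{definition}

We show that a set with small boundary either splits into a few finished sets or contains many disjoint cores. We then show that any three disjoint cores lie in a row.

\subsection{Finding cores}

\begin{lemma}\label{lem:peel}
Given $B\subseteq U$ and $s>0$, one can find in polynomial time a partition $(Z,B_1,B_2)$ of $B$ with $f(Z)\le3s/2$ such that either
\begin{enumerate}[(i)]
\item $B_2=\emptyset$, the set $B_1$ is linked, and $f(B_1)\le f(B)$; or
\item $f(B_1),f(B_2)\le f(B)-s$.
\end{enumerate}
\end{lemma}
\begin{proof}
We maintain a partition $(Z,Q)$ of $B$, initially $(\emptyset,B)$, with $f(Q)>f(B)-s$ and $f(Z)\le\frac32(f(B)-f(Q))$. Call the oracle on $Q$. If $Q$ is linked, we have (i). Otherwise we get a sparse partition $(Q_1,Q_2)$, say with $f(Q_1)\ge f(Q_2)$. By~\eqref{eq:split}, $f(Q_1)\le f(Q)-\frac23f(Q_2)$. If $f(Q_1)\le f(B)-s$, then $(Z,Q_1,Q_2)$ satisfies (ii). If not, we move $Q_2$ to $Z$. This preserves the invariant and makes $Q$ smaller.
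\end{proof}

\begin{lemma}\label{lem:decompose}
Given $B\subseteq U$ with $f(B)=\Oh(\sigma)$, one can find in polynomial time a refutation, or a partition of $B$ into $\Oh(1)$ sets, each of which has $f=\Oh(\sigma)$ and is labelled as a finished set or as a core.
\end{lemma}
\begin{proof}
Let $M=f(B)$. We split $B$ into at most four sets. Each of them either receives a label and has $f\le2M$, or has $f\le M-\sigma/4$ and is treated recursively. The recursion has constant depth, so this suffices.

\medskip\noindent\emph{Case 1: $M\le\sigma$.} Then $B$ is paid or is a core.

\medskip\noindent\emph{Case 2: $\sigma<M\le300\sigma$.} Apply Lemma~\ref{lem:peel} with $s=\sigma/2$. We recurse on $Z$, since $f(Z)\le3\sigma/4$. In outcome (ii) we also recurse on $B_1$ and $B_2$. In outcome (i), apply Lemma~\ref{lem:menger} to $B_1$ and the set of its poor elements, obtaining $Y$. If $Y$ is unpaid, then $B_1$ is a core. Otherwise both $Y$ and $B_1\setminus Y$ are paid, and both have $f\le2M$.

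\medskip\noindent\emph{Case 3: $M>300\sigma$.} Consider each conflict $u,v\in B$ in turn, with witness $A\ni u$. By exchanging $(u,A)$ with $(v,U\setminus A)$ if necessary, assume $f(B\cap A)\le f(B\setminus A)$. We have $f(B\setminus A)\le M+6\sigma$ and, by~\eqref{eq:split},
\begin{equation}\label{eq:two}
f(B\cap A)+f(B\setminus A)\le M+12\sigma.
\end{equation}
Apply Lemma~\ref{lem:peel} to $B\setminus A$ with $s=7\sigma$, obtaining $(Z,Q_1,Q_2)$. Both $B\cap A$ and $Z$ have $f\le M-\sigma$. If $Q_1$ and $Q_2$ do too, we recurse on these four sets and are done.

Otherwise outcome (i) occurred, and $f(B\setminus A)\ge f(Q_1)>M-\sigma$. Then~\eqref{eq:two} gives $f(B\cap A)<13\sigma$. We \emph{mark} $u$ and record $A_u=A$ and $Q_u=Q_1$. Thus
\begin{equation}\label{eq:marked}
Q_u\subseteq B\setminus A_u\text{ is linked},\qquad f(B\setminus Q_u)<24\sigma,\qquad\out(u,A_u)\le6\theta\sigma.
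\end{equation}

Suppose that every conflict in $B$ has produced a mark. Apply Lemma~\ref{lem:menger} to $B$ and the marked elements, obtaining $Y$ and $\lambda$. The set $B\setminus Y$ contains no conflict, so it is finished. If $f(Y)\le M/2$, we recurse on $Y$ and are done.

It remains to find a refutation when $\lambda(B)=f(Y)>150\sigma$. Take any ordering $\pi$ and a marked element $u$ that is central for $\lambda$. Let $Q^<$ and $Q^>$ be the parts of $Q_u$ before and after $u$. Since $\lambda(B\setminus Q_u)\le f(B\setminus Q_u)<24\sigma$, each part has weight more than $50\sigma-24\sigma=26\sigma$. So each has $f>26\sigma$. As $Q_u$ is linked, $i(Q^<,Q^>)>26\sigma/L$. The edges counted here span $u$ and are not contained in $A_u$. Central elements carry at least a third of the weight, so
\[
\sum_u\frac{\lambda(u)}{\lambda(B)}\out^\pi(u,A_u)>\frac{8\sigma}{L}.
\]
The left-hand side has the form $\langle c,x^\pi\rangle$, where $c\ge0$ does not depend on $\pi$. By~\eqref{eq:marked}, $\langle c,x\rangle\le6\theta\sigma<4\sigma/L$. So $c$ is a refutation.
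\end{proof}

\begin{lemma}\label{lem:pack}
Given $S\subseteq U$ with $f(S)\le2K\sigma$, one can find in polynomial time a refutation, or $N$ disjoint cores contained in $S$, or a partition of $S$ into $\Oh(1)$ finished sets with $f=\Oh(\sigma)$.
\end{lemma}
\begin{proof}
We maintain a family $\BB$ of disjoint cores in $S$, initially empty, and stop when $|\BB|\ge N$. A round proceeds as follows. The set $S\setminus\bigcup\BB$ has $f\le(2K+300N)\sigma$, and we apply Lemma~\ref{lem:decompose} to it. If a core appears, we add it to $\BB$ and start a new round.

Otherwise we consider each $B\in\BB$ that contains a conflict. A witness splits $B$ into two nonempty sets with $f\le306\sigma$, and we apply Lemma~\ref{lem:decompose} to both. If any cores appear, we replace $B$ by them and start a new round.

If no core appears during a round, then we have the required partition of $S$, because members of $\BB$ without a conflict are finished. Every other round either increases $|\BB|$, or preserves $|\BB|$ and decreases $|\bigcup\BB|$. So there are $\Oh(|U|)$ rounds.
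\end{proof}

\subsection{Triples of cores}

Let $B_1,B_2,B_3$ be disjoint cores. We call $B_2$ a \emph{middle} of this triple if $U\setminus B_2$ has a partition $(X,X')$ with
\begin{equation}\label{eq:middle}
B_1\subseteq X,\qquad B_3\subseteq X',\qquad i(X,X')\le\eps\sigma.
\end{equation}
The definition for $B_1$ and $B_3$ is analogous. If a triple has a middle, then at most $\eps\sigma$ edges meet all three of its cores.

\begin{lemma}\label{lem:triple}
Given three disjoint cores, one can find in polynomial time a refutation, or a middle together with a partition as in~\eqref{eq:middle}.
\end{lemma}
\begin{proof}
Three minimum cut computations find a middle if there is one. Assume there is none. By~\eqref{eq:coherent}, every unpaid subset of $B_j$ has $f>\sigma$. So each $B_j$ is a core of the second kind. It is linked, and Lemma~\ref{lem:menger} gives weights $\lambda_j$ on its poor elements with $\lambda_j(B_j)>\sigma$ and $\lambda_j(Z)\le f(Z)$ for all $Z\subseteq B_j$.

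Let $\eta=\eps\sigma/(3L)$. We claim that for every ordering $\pi$ there is a $j$ such that all $v\in B_j$ central for $\lambda_j$ have $\out^\pi(v,B_j)\ge\eta$. Suppose not. Choose a central $v_j\in B_j$ with $\out^\pi(v_j,B_j)<\eta$ for each $j$, and renumber so that $\pi(v_1)<\pi(v_2)<\pi(v_3)$. Let $X$ and $X'$ be the parts of $U\setminus B_2$ before and after $v_2$. An edge meeting both spans $v_2$ and is not contained in $B_2$. Hence $i(X,X')<\eta$.

Since $B_1$ is linked, one of $B_1\cap X$ and $B_1\cap X'$ has $f<L\eta$. Since $v_1$ is central, $f(B_1\cap X)\ge\lambda_1(B_1\cap X)>\sigma/3>L\eta$. Therefore $f(B_1\cap X')<L\eta$, and symmetrically $f(B_3\cap X)<L\eta$. Move each of these two sets to the other side of $(X,X')$. An edge that meets both sides only after the move lies in the boundary of a moved set. So the new partition is crossed by fewer than $\eta+2L\eta\le\eps\sigma$ edges. Then $B_2$ is a middle, a contradiction.

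By the claim, every ordering $\pi$ satisfies
\[
\sum_{j=1}^3\sum_{v\in B_j}\frac{\lambda_j(v)}{\lambda_j(B_j)}\out^\pi(v,B_j)\ge\frac{\eta}{3}=6\theta\sigma.
\]
The weights are supported on poor elements, so the same expression for $x$ is less than $3\theta\sigma$. Its coefficients form a refutation.
\end{proof}

\section{Sweeping}\label{sec:sweep}

We now prove Theorem~\ref{thm:sweep}. We pull two cores apart with a fixed force, against the resistance of the edges. When they can move no further, all cuts between them are small and no level contains many disjoint cores.

\subsection{States}

\begin{definition}
A \emph{state} consists of an integer $H\ge0$, a function $h\colon U\to\{0,\ldots,H\}$, and two cores $B^-$ and $B^+$, called the \emph{ends}, with $h=0$ on $B^-$ and $h=H$ on $B^+$. When $H=0$ the ends may be left unspecified. The sets $h^{-1}(p)$ are the \emph{levels}.
\end{definition}

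The \emph{length} of an edge $e\subseteq U$ is $\ell(e)=\max h(e)-\min h(e)$. Let $\varphi(0)=0$ and $\varphi(\ell)=1+2K(\ell-1)$ for $\ell\ge1$. The \emph{value} of a state is the integer
\[
\Psi=K\sigma H-\sum_{e\subseteq U}\varphi(\ell(e)).
\]
Shortening an edge by one gains at least $1$. Lengthening it by one costs $1$ if its length was zero, and $2K$ otherwise.

\begin{lemma}\label{lem:bounded}
Every state satisfies $\Psi\le2Km-K\sigma H$.
\end{lemma}
\begin{proof}
For $0\le p<H$, the set $\{h\le p\}$ contains $B^-$ and avoids $B^+$. By~\eqref{eq:coherent} it has $f>\sigma$. Hence $\sum_e\ell(e)=\sum_{p<H}f(\{h\le p\})\ge\sigma H$. Since $\varphi(\ell)\ge2K(\ell-1)$ for all $\ell\ge0$, we get $\sum_e\varphi(\ell(e))\ge2K(\sigma H-m)$.
\end{proof}

\subsection{Improving a state}

\begin{lemma}\label{lem:merge}
If $f(\{h\le p\})>K\sigma$ for some $p$, then one can find a state of larger value.
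\end{lemma}
\begin{proof}
Here $0\le p<H$. Decrease $H$, and all values of $h$ above $p$, by one. This loses $K\sigma$, shortens more than $K\sigma$ edges, and lengthens none.
\end{proof}

\begin{lemma}\label{lem:stretch}
Given $N$ disjoint cores in a level $S=h^{-1}(p)$ with $f(S)\le2K\sigma$, one can find in polynomial time a refutation or a state of larger value.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:triple} to all triples of the given cores. Unless we get a refutation, at most $\binom N3\eps\sigma$ edges meet three or more of them. So the number of incidences between these cores and the edges of $\delta(S)$ is at most $2f(S)+N\binom N3\eps\sigma\le5K\sigma$. Call one of the given cores \emph{deep} if it meets at most $\sigma/8$ edges of $\delta(S)$. Since $N=40K+3$, at least three are deep.

Let $B$ be a deep core. If $p=0$, replace $B^-$ by a second deep core. If $p=H$, replace $B^+$ by a third. The value does not change. Now $B^-$, $B$ and $B^+$ are disjoint, and those among them that lie in $S$ are deep. Apply Lemma~\ref{lem:triple} to this triple, obtaining a middle $D$ and a partition $(X,X')$ of $U\setminus D$.

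\medskip\noindent\emph{Case 1: $D\subseteq S$.} Of the other two cores, one lies in level $0$ and the other in level $H$. This is clear if $D=B$. If $D$ is an end, then $B$ lies in the same level and takes its place. Name the sides so that $X$ contains the first of the two cores and $X'$ the second. Make them the new ends, increase $h$ by one on $X'$, and increase $H$ by one. The result is a state, and the term $K\sigma H$ has grown by $K\sigma$.

Only edges of $\delta(X')$ can become longer, each by at most one. At most $\eps\sigma$ of them meet $X$. The others lie in $\delta(D)$, so there are at most $300\sigma$ of them. Among the latter, those that had positive length lie in $\delta(S)$, and they number at most $\sigma/8$ because $D$ is deep. So the total cost is at most
\[
2K\eps\sigma+300\sigma+2K\sigma/8<K\sigma.
\]

\medskip\noindent\emph{Case 2: $D\not\subseteq S$.} Then $D$ is an end. By symmetry assume that $D=B^+$, so $p<H$. Name the sides so that $B^-\subseteq X$ and $B\subseteq X'$, and let
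\[
Y=\{v\in X':h(v)\le p\}.
\]
This set contains $B$ and avoids both ends, so $f(Y)>\sigma$ by~\eqref{eq:coherent}. Increase $h$ by one on $Y$. The result is a state with the same $H$ and the same ends.

Only edges of $\delta(Y)$ change length, each by at most one. At most $\eps\sigma$ of them meet $X$. If $e\in\delta(Y)$ does not meet $X$, then all its elements outside $Y$ lie in $B^+$ or in $X'\setminus Y$, and hence above level $p$. Such an edge becomes shorter. So the value grows by at least $(1-\eps)\sigma-2K\eps\sigma>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sweep}}

Start from the state with $H=0$, whose value is zero, and repeat the following. If Lemma~\ref{lem:merge} applies, improve the state. Otherwise every set $\{h\le p\}$ has $f\le K\sigma$, so every level has $f\le2K\sigma$. Apply Lemma~\ref{lem:pack} to each level. If some level yields $N$ disjoint cores, improve the state by Lemma~\ref{lem:stretch}.

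The value is an integer and strictly increases. By Lemma~\ref{lem:bounded}, there are at most $2Km$ improvements, and $H\le4m$ throughout. So after polynomial time we have a refutation, or a state in which every set $\{h\le p\}$ has $f\le K\sigma$ and every level is partitioned into $\Oh(1)$ finished sets with $f=\Oh(\sigma)$.

List these sets level by level, in any order within a level. The union of any initial segment of the list consists of a set $\{h\le p\}$ and $\Oh(1)$ further sets with $f=\Oh(\sigma)$. This gives the first condition of Theorem~\ref{thm:sweep}. The second holds because all the sets are finished. This proves Theorem~\ref{thm:sweep}, and with it Theorems~\ref{thm:main}--\ref{thm:median}.\qed

\section{Conclusions}\label{sec:conc}

Pathwidth, cutwidth, minimum linear arrangement and the minimum size of an interval supergraph all reduce to sparsest cut with a constant loss in the ratio. The reduction uses the cut algorithm as a black box, so any better approximation for weighted sparsest vertex cut improves all four. Our constant is very large, mainly because of the recursion in Lemma~\ref{lem:decompose}. It would be interesting to determine the best constant in Theorem~\ref{thm:median}, and to avoid the ellipsoid method.

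Theorem~\ref{thm:main} has no analogue for proper interval completions unless $\mathsf{NP}\subseteq\mathsf{BPP}$, since bandwidth is NP-hard to approximate within any constant already on trees~\cite{dfu}. Our guarantee for the size of an interval supergraph concerns all its edges. We leave open whether the number of \emph{added} edges can be approximated within a constant on planar graphs.

\end{document}
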